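\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, enumerate, hyperref}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\K{\mathbb{K}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\NN{\mathcal{N}}
\def\Hom{\operatorname{Hom}}
\def\Kh{\operatorname{Kh}}
\def\hTr{\operatorname{hTr}}
\def\Aut{\operatorname{Aut}}
\def\wt{\operatorname{wt}}
\def\id{\operatorname{id}}
\def\tb{\operatorname{tb}}

\begin{document}
\title{Two-handles, Khovanov homology, and root systems}
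\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the plumbing of $(-2)$-spheres along a tree. We prove that a nonzero homology class of $X$ is represented by a smooth connected surface attaining equality in the adjunction inequality if and only if it is a root of the Kac--Moody algebra of the tree. The same holds for traces of positive pure braids. It follows that the diffeomorphisms of $X$ act on homology through a finite extension of the Weyl group. This group is often thin, even though all Seiberg--Witten basic classes vanish on $X$. The proof starts from the two-handle formula for skein lasagna modules, and replaces the cabling relations by a truncation in a derived annular category.
\end{abstract}
\maketitle

\section{Introduction}

A basic invariant of a smooth four-manifold $X$ is its genus function: for $\beta\in H_2(X;\Z)$, the number $g(\beta)$ is the least genus of a closed, connected, embedded surface representing $\beta$. The main lower bounds come from the adjunction inequalities of gauge theory. If $X$ is a Stein domain with $c_1=0$, they say that
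\begin{equation}\label{eq:adj}
g(\beta)\ \geq\ 1+\tfrac12\beta^2 \qquad\text{for } \beta\neq 0;
\end{equation}
see \cite{LM, AM}. This bound depends only on the intersection form. It does not tell us which classes of square $-2$ are represented by spheres, or which classes of square $0$ are represented by tori.

Khovanov homology offers another approach, through the skein lasagna modules of Morrison, Walker and Wedrich \cite{MWW}. The handle formulas of Manolescu--Neithalath \cite{MN} and Manolescu--Walker--Wedrich \cite{MaWW} express these modules in terms of the homologies of all cables of the attaching link of the $2$-handles. Ren and Willis \cite{RW} used this description to obtain genus bounds and to detect exotic four-manifolds. Their diagrammatic estimates require the framings to be sufficiently negative, and they formulated a conjecture about the Stein case.

In this paper we show that Khovanov homology can determine exactly when \eqref{eq:adj} is an equality, and that the answer need not be a function of the intersection form. Let $\Gamma$ be a finite graph without loops, with $n_{ij}$ edges between the vertices $i$ and $j$. It defines a lattice with a basis $\alpha_1,\dots,\alpha_r$ such that $\alpha_i^2=-2$ and $\alpha_i\cdot\alpha_j=n_{ij}$. Up to the sign of the form, this is the root lattice of the symmetric Kac--Moody algebra with Dynkin diagram $\Gamma$.

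\begin{theorem}\label{Thm:main}
Let $X$ be one of the following simply connected four-manifolds:
\begin{itemize}
\item the plumbing of disk bundles over $S^2$ of Euler number $-2$ along a tree $\Gamma$;
\item the result of attaching $(-2)$-framed $2$-handles to $B^4$ along the closure of a positive pure braid, in which case $\Gamma$ is the graph given by the linking numbers.
\end{itemize}
Identify $H_2(X;\Z)$ with the root lattice of $\Gamma$, and let $\beta\neq0$. If $\beta$ is a root, then $g(\beta)=1+\frac12\beta^2$. If $\beta$ is not a root, then $g(\beta)\geq 2+\frac12\beta^2$. (See Theorem~\ref{thm:main} for a more general statement.)
\end{theorem}

For spheres, a covering argument removes the restriction on the graph.

\begin{corollary}\label{Cor:spheres}
Let $P_\Gamma$ be the plumbing of $(-2)$-spheres along any finite graph $\Gamma$ without loops, with all intersections positive. A class of square $-2$ in $H_2(P_\Gamma;\Z)$ is represented by a smoothly embedded sphere if and only if it is a real root.
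\end{corollary}

\begin{example}\label{ex:stars}
Take the tree with two adjacent vertices $c,c'$, each carrying seven leaves. The intersection form is nondegenerate, with $b^+=2$ and $b^-=14$. Let $u_k$ be $2c$ plus the sum of $k$ leaves at $c$, and define $u'_k$ in the same way at $c'$. Then $(u_6-u_5')^2=-2$ and $(u_6-u_6')^2=0$. These classes have coefficients of both signs, so they are not roots. The first is not represented by a sphere, and the second is not represented by a torus.
\end{example}

Theorem~\ref{Thm:main} shows that the root system is an invariant of the smooth structure. This determines how diffeomorphisms act on homology. Let $W$ be the Weyl group of $\Gamma$, and let $G(X)$ be the group of isometries of $H_2(X;\Z)$ induced by orientation-preserving diffeomorphisms.

\begin{theorem}\label{Thm:diff}
Let $X$ be as in Theorem~\ref{Thm:main}, with $\Gamma$ connected.
\begin{enumerate}[(a)]
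\item The group $G(X)$ contains $W$, and is contained in the group generated by $W$, $\Aut(\Gamma)$ and $-1$. For the plumbing along a tree, it equals the latter group.
\item If the intersection form is nondegenerate and $b^+,b^-\geq 2$, then $G(X)$ has infinite index in the group of isometries induced by homeomorphisms.
\end{enumerate}
\end{theorem}

For a tree as in (b), the Weyl group is Zariski dense in the orthogonal group \cite{BH}, so $G(X)$ is a thin group. Under the hypotheses of (b), every Seiberg--Witten basic class of every closed four-manifold containing $X$ vanishes on $H_2(X;\Z)$; see Proposition~\ref{prop:SW}. Thus no adjunction inequality obtained from such an embedding improves on \eqref{eq:adj}.

Reflection groups have appeared before in the study of rational surfaces, where $b^+=1$ and one can use the chamber structure of the gauge-theoretic invariants; see Friedman--Morgan \cite{FM} and Li--Li \cite{LL}. For elliptic surfaces with $b^+>1$ the behavior is the opposite of ours: the reflections in embedded spheres generate an arithmetic group \cite{Lo}. Theorem~\ref{Thm:main} can also be viewed as a smooth analogue of Kac's theorem \cite{Kac80}, which identifies the positive roots with the dimension vectors of indecomposable quiver representations. Quiver algebras are known to describe the Fukaya categories of tree plumbings \cite{EL}, but our surfaces are not assumed to be Lagrangian.

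Let us outline the proof. As in the $2$-handle formula, we cut a surface along the cocores of the handles, and obtain a class in the Khovanov homology of a cable of the attaching link. We work with the grading $\delta$ that appears in Ng's bound on the Thurston--Bennequin number \cite{Ng}. The cable is a satellite of a Legendrian link, with a negative full twist as its pattern. We regard this pattern as an object of the derived annular category of \cite{GHW, HRW}, and show that $\delta$ defines a t-structure there. In place of the relations in the $2$-handle formula, we truncate the pattern to its top degree. The class of the surface survives the truncation. If the surface attains equality in \eqref{eq:adj}, its class then lies in the lowest possible degree, where it can be compared with the homology of a positive diagram. The comparison gives the following, which is the heart of the paper.

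\begin{theorem}\label{Thm:coherent}
Let $X$ be as in Theorem~\ref{Thm:main}, and let $\Sigma\subset X$ be a closed connected surface of genus $g$ in a class $\beta\neq 0$ with $2g-2=\beta^2$. Then all nonzero coefficients of $\beta$ have the same sign, and the support of $\beta$ is connected. (See Theorem~\ref{thm:coherent}.)
\end{theorem}

The Weyl group acts by diffeomorphisms, so this applies to the whole orbit of $\beta$, and it follows that $\beta$ is a root. The argument uses no gauge theory, and it reproves \eqref{eq:adj} for these manifolds along the way.

Our method improves \eqref{eq:adj} by only one unit of genus, and it does not apply to closed manifolds. In particular, we do not know the answer to the following.

\begin{question}
In Example~\ref{ex:stars}, is $g(\beta)-\frac12\beta^2$ unbounded on the set of classes with $\beta^2\geq0$?
\end{question}

\medskip
{\bf Organization of the paper.} Section~\ref{sec:prelim} collects background on root systems and Khovanov complexes, and computes the lowest degree homology of certain positive diagrams. In Section~\ref{sec:annular} we construct the t-structure and the satellite functors. Section~\ref{sec:handles} applies them to $2$-handles and proves Theorem~\ref{Thm:coherent}. The remaining results are deduced in Section~\ref{sec:roots}.

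\medskip
{\bf Conventions.} Manifolds and surfaces are smooth and oriented. Tangle diagrams carry the blackboard framing. For $m\in\N^r$ we write $|m|=\sum m_i$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Root systems}
Let $\Lambda$ be the lattice of the graph $\Gamma$. The Weyl group $W$ is generated by the reflections $s_i(\beta)=\beta+(\beta\cdot\alpha_i)\alpha_i$. A nonzero class $\beta=\sum\beta_i\alpha_i$ is \emph{positive} if all $\beta_i\geq0$. Its \emph{support} is the full subgraph on the vertices with $\beta_i\neq0$. We call $\beta$ \emph{coherent} if it has connected support and one of $\pm\beta$ is positive. Set
\[
\mathcal F=\{\beta \text{ positive, with connected support, and } \beta\cdot\alpha_i\geq0 \text{ for all } i\}.
\]
The \emph{real roots} are the $W$-translates of the $\alpha_i$, and the \emph{imaginary roots} are the elements of $\pm W\mathcal F$; see \cite[Theorem 5.4]{Kac}. Every root is coherent. We need the following standard converse.

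\begin{lemma}\label{lem:roots}
If $\beta^2\geq-2$ and every element of $W\beta$ is coherent, then $\beta$ is a root.
\end{lemma}

\begin{proof}
After changing the sign and applying $W$, we may assume that $\beta$ is positive, and that $\sum\beta_i$ is minimal among the positive elements of its orbit. If $\beta\notin\mathcal F$, then $\beta\cdot\alpha_i<0$ for some $i$. By minimality $s_i\beta$ is not positive, so $-s_i\beta$ is positive. Since $s_i$ only changes the $i$th coefficient, we get $\beta=k\alpha_i$. The inequality $-2k^2\geq-2$ gives $k=1$.
\end{proof}

\subsection{Khovanov complexes}
Let $R=\Q[t]$ with $\deg t=2$, and let $\K=\Q[t^{\pm1}]$. We use Lee's Frobenius algebra $A=R[x]/(x^2-t^2)$, with counit $\epsilon(1)=0$, $\epsilon(x)=1$. As the module of a circle, it has $1$ in degree $-1$ and $x$ in degree $1$. We work in the corresponding Bar-Natan categories of crossingless tangles and dotted cobordisms \cite{BN}. A dot has degree $2$, and a saddle has degree $1$.

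For a tangle diagram $T$, let $C(T)$ be the cube of resolutions in which a positive crossing gives the saddle \emph{from} the disoriented smoothing \emph{to} the oriented one, with no degree shifts. Thus $C(T)$ is the usual complex of the mirror image. We denote the resulting grading by $\delta$, and the homological grading by $h$. The differential raises both by one, and the shift $[1]$ lowers both by one. Overall shifts in $h$ alone will be suppressed. We write $H^j$ for the homology in degree $\delta=j$, summed over all $h$.

The complex $C(T)$ is a homotopy invariant of the framed tangle, and it is functorial up to sign \cite{BN}. Adding a positive kink applies the shift $[1]$, and adding a negative kink applies $[-1]$. Up to homotopy, a dot changes sign when it moves through a crossing.

Let $D$ be a link diagram with writhe $w(D)$. The group $H^j(C(D)/t)$ is dual to the sum of the rational Khovanov groups $\Kh^{a,b}(D)$ with $b-a=j+w(D)$. Ng \cite{Ng} proved that $\Kh^{a,b}=0$ for $b-a<\tb$, for every Legendrian representative. A bounded complex of finitely generated graded free $R$-modules is homotopy equivalent to one whose generators form a basis of its homology modulo $t$. Hence we have:

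\begin{fact}\label{fact:Ng}
If $D$ represents a Legendrian link with its contact framing, then $C(D)$ is homotopy equivalent to a free complex generated in degrees $\delta\geq0$. For the mirror image of $D$, the same holds with $\delta\leq0$. If $D$ is obtained by smoothing the cusps of a front with $n$ left cusps, the same holds with $\delta\geq-n$.
\end{fact}

Over $\K$, the idempotents $(1\pm x/t)/2$ split every arc and circle into two \emph{colors}. The next statement is due to Lee \cite{Lee} and Rasmussen \cite[Proposition 4.1]{Ra}; see also \cite{BM}.

\begin{fact}\label{fact:Lee}
The \emph{Lee homology} $H^*(C(D))\otimes\K$ has a basis $x_o$ indexed by the orientations $o$ of $D$. The generator $x_o$ is a coloring of the oriented resolution for $o$, and the other colored resolutions span an acyclic subcomplex. The parity of $\delta(x_o)$ is that of $w(D)$ plus the number of components. Isotopies preserve these generators up to units.

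A connected surface $\Sigma\subset B^4$ with nonempty boundary $(D,o)$ defines a class in $H^j(C(D))$, where $j=-\chi(\Sigma)-w(D,o)$. Its image in Lee homology is $ax_o+a'x_{-o}$ with $a,a'\neq0$.
\end{fact}

\subsection{Nested positive diagrams}
We draw braids from left to right. Consider the smallest class of tangle diagrams that contains the positive braid words and is closed under three operations: composition, placing one diagram above another, and closing the top strand by an arc running above the diagram. A link diagram $D$ in this class is called \emph{nested positive}. Its number $s(D)$ of closing arcs is also its number of Seifert circles. Putting two cusps on each closing arc turns $D$ into a Legendrian front.

\begin{definition}\label{def:adm}
An oriented link $L$ is \emph{admissible} if it has a nested positive diagram in which no component crosses itself. We let $X_L$ be obtained from $B^4$ by attaching a $(-2)$-framed $2$-handle along each component, and we let $\Gamma$ be the graph given by the linking numbers.
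\end{definition}

Closures of positive pure braids are admissible. So is the connected sum of positive Hopf links along a tree, whose trace is the plumbing along that tree. To draw it, choose a root and define $(1,1)$-tangles $T_v$ starting from the leaves. For each child $u$ of $v$, compose $\sigma_1^2$ with the tangle that has $T_u$ on its top strand, and close the top strand. Let $T_v$ be the composite of these tangles, and finally close up the tangle at the root.

In a diagram as in Definition~\ref{def:adm}, every component is a simple closed curve, so it contains exactly one closing arc. This has two consequences. First, $L$ has a Legendrian representative in which all components have $\tb=-1$. Second, if $L$ has $r$ components, then the diagram has $r$ Seifert circles. By Yamada's theorem \cite{Ya}, $L$ is then the closure of an $r$-strand braid. This braid is pure, although it need not be positive.

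For a nested positive diagram $D$, the oriented resolution is the last vertex of the cube. Labeling all its circles by $1$ gives a cycle $v_D$ of degree $-s(D)$.

\begin{proposition}\label{prop:positive}
Let $D$ be nested positive, and let $s=s(D)$. Then $H^j(C(D))=0$ for $j<-s$, and $H^{-s}(C(D))$ is one-dimensional, spanned by $v_D$. In Lee homology, $v_D$ has a nonzero coefficient on every $x_o$ such that all crossings are positive for $o$.
\end{proposition}

\begin{proof}
The cycle $v_D$ is the sum of all colorings of the oriented resolution. Fact~\ref{fact:Lee} gives the last assertion, and shows that $[v_D]\neq0$. It remains to prove the vanishing, and that $\dim H^{-s}\leq1$. We use induction on the total number of crossings and closing arcs, starting from the empty diagram.

An innermost closing arc closes the top strand of a positive braid word. If this word is reduced as a permutation, braid relations turn it into a word that contains the top generator at most once. The closing arc then produces either a positive kink or a split circle. Removing it gives a nested positive diagram with $s-1$ closing arcs, and the claim follows by induction.

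Otherwise, braid relations turn the word into one that contains a square $\sigma^2$ of a generator. Write $D[\tau]$ for the diagram with $\tau$ in place of this square, and let $e$ be the disoriented smoothing of $\sigma$. Since $\sigma e$ is $e$ with a negative kink, we have exact triangles
\[
C(D[1])\to C(D[\sigma])\to C(D[e]),\qquad C(D[\sigma])\to C(D[\sigma^2])\to C(D[e])[-1].
\]
The inductive hypothesis applies to $D[1]$ and $D[\sigma]$, and the first map sends $v_{D[1]}$ to $v_{D[\sigma]}$. That map is therefore an isomorphism on $H^j$ for $j\leq-s$. Hence $H^j(C(D[e]))=0$ for $j<-s$. The second triangle now shows that $H^j(C(D[\sigma]))\to H^j(C(D[\sigma^2]))$ is onto for $j\leq-s$.
\end{proof}

\section{The derived annular category}\label{sec:annular}

\subsection{Horizontal traces}
Fix $r$ and a class in $(\Z/2)^r$. Let $\B$ be the $r$-fold tensor power of the Bar-Natan $2$-category, restricted to the objects $m\in\N^r$ in this class. Thus an object of $\B(m,n)$ is an $r$-tuple of crossingless tangles, the $i$th having $m_i$ and $n_i$ endpoints. We draw the $r$ tangles next to each other in a rectangle, and allow rectangles of variable length, so that composition is strictly associative. The morphism spaces in $\B(m,n)$ are free over $R$. They agree with the morphism spaces between the juxtaposed tangles in the ordinary Bar-Natan category.

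By a \emph{bimodule} $\NN$ we mean dg categories $\NN(m,n)$ with strictly associative left and right actions of $\B$. For example, $\B$ is a bimodule. We recall the dg horizontal trace from \cite[Section 6.4]{GHW} and \cite[Section 5]{HRW}, allowing coefficients in $\NN$. The objects of $\hTr(\NN)$ are pairs $(m,N)$ with $N\in\NN(m,m)$. The morphisms from $(m,N)$ to $(n,N')$ form the normalized total complex of the simplicial object whose $k$-simplices are
\begin{equation}\label{eq:bar}
\bigoplus_{a_0,\dots,a_k\in\B(m,n)}\Hom(a_0N,\,N'a_k)\otimes\Hom(a_k,a_{k-1})\otimes\dots\otimes\Hom(a_1,a_0).
\end{equation}
This is a Hochschild complex of the category $\B(m,n)$. The $k$-simplices are shifted by $[k]$. Composition is defined on simplices by composing the tangles $a_i$, and on total complexes by the shuffle product. By freeness over $R$, a map of bimodules that is a quasi-isomorphism on morphism complexes induces a functor of traces with the same property.

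The morphism complexes of $\hTr(\B)$ lie in $h\leq0$. Their homology in $h=0$ is the underived trace, which is the Bar-Natan category of $r$ annuli \cite{QR, BPW}. Write $c^m=(m,\id)$; it consists of $m_i$ essential circles in the $i$th annulus. Using isotopies and removing trivial circles, every object is isomorphic to a sum of shifts of objects $c^d$.

We work in the derived category of dg modules over $\hTr(\B)$, and write $\Hom^j$ for the morphisms of degree $\delta=j$, summed over all $h$. A \emph{pattern} is an $r$-tuple $T$ of $(m_i,m_i)$-tangle diagrams. Its complex $C(T)$ is a complex over $\B(m,m)$, so it defines an object $\widehat T$ of the derived category.

\subsection{The t-structure}

\begin{lemma}\label{lem:hom}
\begin{enumerate}[(a)]
\item If $p$ is a tuple of positive braids, possibly trivial, then $\Hom^j(c^m,\widehat p\,)=0$ and $\Hom^j(\widehat{p^{-1}},c^m)=0$ for all $j<0$.
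\item The space $\Hom^0(c^m,c^n)$ lies in $h=0$, and has a basis given by the identity cobordisms of the circle-free tangles in $\B(m,n)$. These spaces form the $r$-fold tensor power of the Temperley--Lieb category with loop value $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Morita invariance, in \eqref{eq:bar} we may let the $a_i$ run over one representative of each isotopy class of circle-free tangles. The morphisms between these have an $R$-basis consisting of the identities and of elements of positive degree. In the normalized complex, a chain $f\otimes g_1\otimes\dots\otimes g_k$ therefore has degree
\begin{equation}\label{eq:deg}
\delta(f)+\sum_i(\deg g_i-1)\ \geq\ \delta(f).
\end{equation}

For (a), the element $f$ lies in $\Hom(a,C(p)a')$ or in $\Hom(aC(p^{-1}),a')$. Suppose $a$ has $2l$ endpoints in total. Either complex is $C(D)[-l]$, where $D$ is a plat closure of a positive braid on $2l$ strands. Such a plat is a front with $l$ left cusps. By Fact~\ref{fact:Ng}, the homology of either complex lies in $\delta\geq0$. Filtering by $k$ and using \eqref{eq:deg} proves (a).

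For (b), the whole normalized complex lies in $\delta\geq0$, so $\Hom^0$ is the space of cycles of degree zero. The chains with $k=0$ give the asserted basis. We must show that there are no such cycles with $k>0$.

A chain of degree zero does not involve $t$. A cycle thus reduces modulo $t$ to a cycle in the normalized Hochschild complex of a tensor product $E$ of Khovanov's arc algebras, and this reduction is injective. We have $E=eE'e$, where $E'$ is the tensor product of the extended arc algebras of \cite{CK, BS} and $e$ is a sum of standard idempotents. The algebra $E'$ is nonnegatively graded, and its degree zero part is spanned by its standard idempotents. It is quasi-hereditary \cite{BS}, so it has finite global dimension. By \cite[Proposition 2.5]{Ke}, its Hochschild homology vanishes for $k>0$; this fact is also used in \cite{BPW}. The Hochschild complex of $E'$, normalized relative to the idempotents, contains that of $E$. By \eqref{eq:deg} it also lies in $\delta\geq0$, so it has no boundaries of degree zero. Hence our cycle is zero.

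Finally, a closed circle in a composite tangle splits it into two shifted copies of the same tangle. In the trace this multiplies the identity by $2$.
\end{proof}

The Temperley--Lieb category with loop value $2$ is semisimple over $\Q$. Let $S_d$ be the summand of $c^d$ cut out by the Jones--Wenzl idempotents. Then $c^d$ is the sum of $S_d$ and of objects $S_{d'}$ with $d'\leq d$ and $d'\neq d$. In the underived setting these objects appear in \cite{GLW, QR}.

Let $\A$ be the triangulated category generated by the $S_d$ and their shifts in $h$. It contains the objects $\widehat T$ of all patterns. Let $\A^{\geq j}$ consist of the finite iterated extensions of objects $S_d[-i]$ with $i\geq j$, and define $\A^{\leq j}$ using $i\leq j$.

\begin{proposition}\label{prop:t}
These subcategories form a bounded t-structure on $\A$. Its heart is a finite length abelian category whose simple objects are the $S_d$ and their shifts in $h$. If $p$ is a tuple of positive braids, then $\widehat p\in\A^{\geq0}$ and $\widehat{p^{-1}}\in\A^{\leq0}$.
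\end{proposition}

\begin{proof}
By Lemma~\ref{lem:hom}, there are no morphisms of negative degree between the $S_d$, and every nonzero homogeneous morphism of degree zero is invertible. The first two assertions are the usual consequence of these properties; compare \cite{Al}. We recall the reason. Suppose that in an iterated extension a factor $S[-i]$ is followed by a quotient factor $S'[-i']$ with $i'<i$. The extension class has degree $1+i'-i\leq0$, so it is zero or invertible. The two factors can then be exchanged or cancelled. After finitely many steps the factors are in increasing order, and this gives the truncations.

If the first factor of such an ordered extension $Y$ is $S_d[-i]$, then $\Hom^i(S_d,Y)\neq0$. If the last factor is $S_d[-i]$, then $\Hom^{-i}(Y,S_d)\neq0$. The final assertion now follows from Lemma~\ref{lem:hom}(a).
\end{proof}

\subsection{Weights}
We now extend scalars to $\K$. Number the $|m|$ strands of an object $m$ consecutively. A coloring $\kappa\in\{\pm1\}^{|m|}$ defines an idempotent $e_\kappa=\prod_j(1+\kappa_jx_j/t)/2$, where $x_j$ is a dot at the $j$th endpoint. Its \emph{weight} $\wt(\kappa)\in\Z^r$ has as $i$th entry the sum of $(-1)^j\kappa_j$ over the strands in the $i$th group.

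\begin{lemma}\label{lem:weights}
For every $Y\in\A$, the object $Y\otimes\K$ is a finite direct sum of shifts of objects $E_\gamma$, indexed by weights $\gamma$. The graded endomorphism ring of $E_\gamma$ is $\K$, and there are no morphisms between $E_\gamma$ and $E_{\gamma'}$ for $\gamma\neq\gamma'$. For a pattern $T$, the summand $e_\kappa\widehat T$ is a sum of shifts of $E_{\wt(\kappa)}$.
\end{lemma}

\begin{proof}
Over $\K$, a crossingless tangle splits according to the colors of its components. Between two colored tangles, the morphism space is zero if the boundary colorings differ. Otherwise it has rank one and is generated by an isomorphism \cite{BM}. So $\B(m,n)\otimes\K$ is Morita equivalent to a product of copies of $\K$, one for each pair of colorings $(\kappa,\kappa')$ that extends over a tangle. These are the pairs of equal weight.

It follows that the morphism complex from $e_\kappa c^m$ to $e_{\kappa'}c^n$ is acyclic if the weights differ. If they agree, its homology has rank one, generated by the identity cobordism of any colored tangle with this boundary. These generators compose like matrix units. We take $E_\gamma=e_\kappa c^m$ for any $\kappa$ of weight $\gamma$, and the first two assertions follow.

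For the last one, the sum of $(-1)^jx_j$ over the $i$th group commutes with every crossingless tangle. It thus defines a natural endomorphism of the identity functor of $\hTr(\B)$. This acts as $\gamma_it$ on $E_\gamma$, and as $\wt(\kappa)_i\,t$ on $e_\kappa\widehat T$.
\end{proof}

\subsection{Satellites}
Let $b$ be a framed pure braid on $r$ strands, drawn with kinks to record the framings. Let $b^m$ be its blackboard cable, with $m_i$ copies of the $i$th strand.

\begin{proposition}\label{prop:satellite}
There is an exact $R$-linear functor $F_b$ from $\A$ to the derived category of graded $R$-modules such that, for every pattern $T$,
\[
F_b(\widehat T)\ \cong\ C(\text{closure of } b^mT).
\]
This isomorphism is natural for chain maps between the complexes $C(T)$ over $\B(m,m)$. The construction commutes with extension of scalars to $\K$.
\end{proposition}

\begin{proof}
Write $B_m=C(b^m)$, with $h$ normalized to vanish on the oriented resolution for the alternating orientation of the strands. This complex is invertible up to homotopy. Sliding a crossingless tangle $u\in\B(m,n)$ along the cables gives a homotopy equivalence of degree zero
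\[
\phi_u\colon uB_m\longrightarrow B_nu.
\]
By functoriality, up to homotopy and sign, the maps $\phi_u$ are natural in $u$ and satisfy $\phi_{u'u}=(\phi_{u'}u)(u'\phi_u)$. They commute with dots up to homotopy, because each strand of $b^m$ passes through an even number of crossings.

\smallskip
\emph{Step 1: removing the signs.} Over $\K$, let $u_+$ be the summand of $u$ in which all components have color $+$. Let $B_m^+$ be the summand of $B_m$ in which the left endpoints have color $+$. Up to homotopy, its right endpoints also have color $+$. Since $B_m^+$ is invertible, the proof of Lemma~\ref{lem:weights} gives a homogeneous equivalence $\psi_m\colon B_m^+\to(\id_m)_+$. The existence of the maps $\phi_u$ shows that we can choose all the $\psi_m$ of the same degree.

Under these equivalences, $\phi_u$ restricts to an automorphism of $u_+$ of degree zero, that is, to a nonzero rational number. Rescale $\phi_u$ to make this number $1$. The naturality and composition identities still hold up to nonzero rational factors. Births, deaths and saddles restrict to isomorphisms between the summands $u_+$, so restricting to these summands shows that all the factors equal $1$.

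\smallskip
\emph{Step 2: a chain of bimodules.} Let $\NN(m,n)$ be the dg category whose objects are the formal composites $uB_kv$, with $v\in\B(m,k)$ and $u\in\B(k,n)$. Its morphism complexes are those between the corresponding complexes of tangles. Composition of tangles makes $\NN$ a bimodule.

We have $uB_kv\simeq B_nuv$ and $B_n$ is invertible. Therefore the morphism complex from $uB_kv$ to $u'B_{k'}v'$ has homology only in $h=0$, where it is identified with $\Hom(uv,u'v')$. Explicitly, the class of $f$ corresponds to the unique $g$ such that
\[
B_ng\ \simeq\ (\phi_{u'}v')\circ f\circ(\phi_uv)^{-1}.
\]
By Step 1, this identification respects both actions of $\B$. Let $\tau\NN$ be obtained by truncating all morphism complexes to $h\leq0$, keeping only the cycles in $h=0$. We obtain strict maps of bimodules
\[
\NN\ \longleftarrow\ \tau\NN\ \longrightarrow\ \B,
\]
where the second sends $uB_kv$ to $uv$. Both are surjective on objects and are quasi-isomorphisms on morphism complexes. They induce quasi-equivalences of the traces.

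\smallskip
\emph{Step 3: closing up.} Send an object $(m,N)$ of $\hTr(\NN)$ to the complex of free $R$-modules associated to the planar closure of $N$. A $0$-simplex $f\colon aN\to N'a$ is a matrix of cobordisms whose two opposite sides are both $a$. Gluing these sides gives a map between the closures. Send the $k$-simplices with $k>0$ to zero. The two faces of a $1$-simplex give isotopic cobordisms after gluing, so this is a dg functor.

Together with Step 2, it defines $F_b$. The dg functor $\B(m,m)\to\hTr(\B)$, $a\mapsto(m,a)$, lifts to $\hTr(\tau\NN)$ by $a\mapsto(m,B_ma)$. This gives the formula for $F_b(\widehat T)$ and its naturality.
\end{proof}

By Lemma~\ref{lem:weights}, the Lee homology $H^*(F_bY)\otimes\K$ decomposes by weights, naturally in $Y\in\A$. Suppose that $T$ is a framed pure braid. Then each component of the closure of $b^mT$ passes through exactly one of the $|m|$ endpoints. In Lee homology, $e_\kappa$ is therefore the projection onto a single generator $x_o$. In particular, $F_b(E_\gamma)$ has homology of rank one, and hence so does $F_b(Y)$ exactly when $Y$ is a single shift of some $E_\gamma$. Lee's rule for the colors shows that, after fixing one overall sign convention,
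\begin{equation}\label{eq:weight}
\text{the weight of $x_o$ is the vector of algebraic numbers of strands in the $r$ cables.}
\end{equation}

\section{Two-handles}\label{sec:handles}

Throughout this section, $L$ is an admissible link with $r$ components. Choose a framed pure braid $b$ whose closure is $L$ with all framings equal to $-1$, and write $F=F_b$.

The complex $F(c^d)$ belongs to a cable of a Legendrian link by contact push-offs, with the contact framing. Facts~\ref{fact:Ng} and~\ref{fact:Lee} give two properties of $F$:
\begin{enumerate}[(F1)]
\item If $Y\in\A^{\geq j}$, then $H^i(FY)=0$ for $i<j$.
\item If $Y$ lies in the heart, then the Lee homology of $FY$ lies in even degrees.
\end{enumerate}
Indeed, both hold for $c^d$, and they pass to summands and extensions. For (F2), note that the cable has $|d|$ components and that its writhe has the parity of $|d|$.

\subsection{Truncating the full twist}
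For $m\in\N^r$, let $P_m\in\A$ be the object of the pattern that consists of the $m_i$-cable of a negative kink in the $i$th group. Then $F(P_m)$ is the complex of the $m$-cable of $L$ with framings $-2$. These are the links that appear in the $2$-handle formula for $X_L$ \cite{MN, MaWW}.

Put $M=|m|$. As a framed tangle, the pattern is a tuple of inverse full twists, with a negative kink on each of the $M$ strands. Proposition~\ref{prop:t} gives $P_m\in\A^{\leq M}$. Truncation yields an exact triangle
\begin{equation}\label{eq:trunc}
P_m'\longrightarrow P_m\xrightarrow{\ \pi\ }Q_m,
\end{equation}
where $P'_m\in\A^{\leq M-1}$ and $Q_m[M]$ lies in the heart.

\begin{proposition}\label{prop:survive}
For every orientation $o$, the Lee generator $x_o$ of $F(P_m)$ has nonzero image in the Lee homology of $F(Q_m)$.
\end{proposition}

\begin{proof}
We first use a different companion. Let $b'$ be the trivial braid with all framings $+1$. The closures of its cables are mirror images of Legendrian links with the contact framing. By Fact~\ref{fact:Ng}, the complex $F_{b'}(P'_m)$ is equivalent to a bounded free complex generated in degrees $\delta\leq M-1$.

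On the other hand, the two framings cancel in $F_{b'}(P_m)$. This is the complex of a $0$-framed unlink, so it is equivalent to $A^{\otimes M}$. The functional $\epsilon^{\otimes M}\colon A^{\otimes M}\to R$ has degree $-M$, and $R$ has no elements of negative degree. Hence the functional vanishes on the image of $F_{b'}(P'_m)$. It does not vanish on any Lee generator, since these are tensor products of the elements $(1\pm x/t)/2$. By exactness, $F_{b'}(\pi)$ is nonzero on every Lee generator.

It follows that, for every coloring $\kappa$, the morphism $e_\kappa P_m\to Q_m\otimes\K$ is nonzero. Its source is a single shift of $E_{\wt(\kappa)}$, because $F_{b'}(e_\kappa P_m)$ has rank one. By Lemma~\ref{lem:weights}, the morphism is split injective. It remains so after applying $F$, and $F(e_\kappa P_m)$ is spanned by the corresponding generator $x_o$.
\end{proof}

\begin{remark}
The object $Q_m$ plays the role that the quotient by the cabling relations plays in \cite{MN, MaWW}. For instance, one of those relations kills the image of the undotted annulus that creates two opposite strands. This annulus is a morphism of degree zero into $P_m$ from an object of $\A^{\leq M-2}$, so it is also killed by $\pi$. The advantage of $Q_m$ is that it is a finite extension of objects $S_d$, all in the same degree.
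\end{remark}

\subsection{The lowest degree}

\begin{proposition}\label{prop:lowest}
Let $\zeta\in H^0(FS_d)$ be nonzero. Let $\gamma$ be obtained from $d$ by changing the sign on any union of connected components of its support in $\Gamma$. Then the image of $\zeta$ in Lee homology has a nonzero component of weight $\gamma$.
\end{proposition}

\begin{proof}
Let $T_d\in\A$ be the object of the tuple of positive full twist braids on $d_i$ strands. The inclusion of the oriented resolution is a morphism $c^d\to T_d$. After applying $F$, it is nonzero on the Lee generator for which all strands are parallel, which has weight $d$. The summands of $c^d$ other than $S_d$ come from smaller cables, so they do not have this weight. Hence the restriction $\iota\colon S_d\to T_d$ is nonzero.

By Proposition~\ref{prop:t}, the object $T_d$ lies in $\A^{\geq0}$ and $S_d$ is simple. Thus $\iota$ embeds $S_d$ into the degree zero cohomology object of $T_d$, and the cone of $\iota$ lies in $\A^{\geq0}$. By (F1), the map
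\[
\iota_*\colon H^0(FS_d)\longrightarrow H^0(FT_d)
\]
is injective.

Let $D$ be a diagram of $L$ as in Definition~\ref{def:adm}, and let $D^d$ be its blackboard cable. It is nested positive, with $s(D^d)=|d|$. The positive full twists cancel the twisting caused by the framing $-1$, and leave one negative kink on each strand. Therefore
\[
F(T_d)\simeq C(D^d)[-|d|].
\]
By Proposition~\ref{prop:positive}, $\iota_*\zeta$ is a nonzero multiple of $v_{D^d}$.

Reverse the orientation of all cables for which $\gamma_i<0$. Two components of $D$ cross only when they are adjacent in $\Gamma$, so all crossings of $D^d$ remain positive. By Proposition~\ref{prop:positive} and \eqref{eq:weight}, the class $\iota_*\zeta$ has a nonzero component of weight $\gamma$. Since $\iota_*$ preserves weights, so does $\zeta$.
\end{proof}

\subsection{Surfaces}

\begin{theorem}\label{thm:coherent}
Let $L$ be admissible, and let $\Sigma\subset X_L$ be a closed connected surface of genus $g$ in a class $\beta\neq0$. Then $2g-2\geq\beta^2$. If equality holds, then $\beta$ is coherent.
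\end{theorem}

\begin{proof}
Make $\Sigma$ transverse to the cocores, and isotope it to meet the $i$th handle in $m_i$ disks parallel to the core. We take for the fixed parity class in Section~\ref{sec:annular} that of $m$. Put $M=|m|$, which is positive because $\beta\neq0$.

The surface $\Sigma^\circ=\Sigma\cap B^4$ is connected and has Euler characteristic $2-2g-M$. Its boundary is the $m$-cable of $L$ with framings $-2$, with an orientation $o$. The algebraic numbers of strands are $\pm\beta$, and the writhe is $\beta^2$. By Fact~\ref{fact:Lee}, $\Sigma^\circ$ defines a class
\[
z\in H^j(FP_m),\qquad j=M+(2g-2-\beta^2),
\]
whose image in Lee homology is $ax_o+a'x_{-o}$ with $a,a'\neq0$.

Let $\bar z\in H^j(FQ_m)$ be the image of $z$ under \eqref{eq:trunc}. The generators $x_o$ and $x_{-o}$ have the distinct weights $\pm\beta$. By Proposition~\ref{prop:survive}, the image of $\bar z$ in Lee homology is nonzero, and it has components only in the weights $\pm\beta$. In particular $\bar z\neq0$. Since $Q_m\in\A^{\geq M}$, property (F1) gives $j\geq M$. This is the inequality.

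Suppose now that $j=M$. Choose a composition series
\[
0=Y_0\subset Y_1\subset\dots\subset Y_l=Q_m[M]
\]
in the heart, and regard $\bar z$ as an element of $H^0(FY_l)$. By (F1), the maps $H^0(FY_k)\to H^0(FY_l)$ are injective. Let $k\geq1$ be minimal such that $\bar z$ comes from a class $z_k\in H^0(FY_k)$. Write $Y_k/Y_{k-1}=S_d$. By minimality, the image $\zeta\in H^0(FS_d)$ of $z_k$ is nonzero.

By (F2), the Lee homologies of $FY_k$, $FY_l$ and $F(Y_l/Y_k)$ lie in even degrees. The connecting map in their long exact sequence has degree one, so it vanishes. Hence the Lee homology of $FY_k$ injects into that of $FY_l$. It follows that $z_k$, and therefore also $\zeta$, has Lee components only in the weights $\pm\beta$.

We compare this with Proposition~\ref{prop:lowest}. Taking $\gamma=d$ shows that $d=\pm\beta$. If the support of $d$ were disconnected, changing the sign on one component would give a weight of $\zeta$ different from $\pm d$. So the support is connected, and $\beta$ is coherent.
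\end{proof}

\section{Roots and diffeomorphisms}\label{sec:roots}

\subsection{Realizing the roots}
Let $L$ be admissible. In the diagram from Definition~\ref{def:adm}, order the components, and change every crossing where a later component passes over an earlier one. The result is an unlink. All crossings are positive, so exactly $n_{ij}$ changes occur between the components $i$ and $j$. The components therefore bound embedded disks in $B^4$ that meet pairwise in $n_{ij}$ points. These points are all positive, because the linking number is $n_{ij}$.

Adding the cores gives spheres $\Sigma_i\subset X_L$ in the classes $\alpha_i$, with $n_{ij}$ positive transverse intersections. The Dehn twist about $\Sigma_i$ is supported near $\Sigma_i$ and acts on homology as $s_i$. Thus $W\subset G(X_L)$.

\begin{proposition}\label{prop:realize}
Every root $\beta$ is represented by a connected surface with $\chi=-\beta^2$.
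\end{proposition}

\begin{proof}
Using $W$ and reversal of orientation, we may assume that $\beta=\alpha_i$ or $\beta\in\mathcal F$. The first case is clear. In the second, we smooth the divisor $\sum\beta_i\Sigma_i$ as one does in a complex surface. All indices below run over the support of $\beta$. Put $k_i=\beta\cdot\alpha_i\geq0$, and let $\nu_i$ be the normal bundle of $\Sigma_i$.

Near each point of $\Sigma_i\cap\Sigma_j$, choose complex coordinates with $\Sigma_i=\{v=0\}$ and $\Sigma_j=\{u=0\}$, and take the curve $u^{\beta_j}v^{\beta_i}=\varepsilon$ for a small $\varepsilon>0$. Near $k_i$ further points of $\Sigma_i$, take the curve $v^{\beta_i}=\varepsilon u$. Over small circles in $\Sigma_i$ around these points, the curves are the $\beta_i$th roots of sections of $\nu_i^{\otimes\beta_i}$. The winding numbers of these sections are $-\beta_j$ and $1$, respectively. Their sum is
\[
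k_i-\sum_{j\neq i} n_{ij}\beta_j=-2\beta_i,
\]
which is the degree of $\nu_i^{\otimes\beta_i}$. So the sections extend without zeros over the rest $\Sigma_i'$ of $\Sigma_i$. Taking $\beta_i$th roots gives a covering of $\Sigma_i'$, and the pieces form a closed embedded surface in the class $\beta$.

Let $v_i=\sum_{j\neq i}n_{ij}$. The local curves of the first kind are unions of annuli, and those of the second kind are disks. Since $\sum k_i=\sum\beta_i(v_i-2)$, we have
\[
\chi=\sum_i\beta_i(2-v_i-k_i)+\sum_ik_i=-\sum_i\beta_ik_i=-\beta^2.
\]

The support is connected, so every component of the surface meets the covering of every $\Sigma_i'$. If some $k_i$ is positive, the covering of that $\Sigma'_i$ is connected, and hence so is the surface.

Otherwise, the support is an affine diagram \cite[Chapter 4]{Kac}. Its lattice is negative semidefinite, with radical generated by a positive class $\theta$, and $\beta=k\theta$. Apply the construction to $\theta$. The class $\theta'$ of any component satisfies $\theta'\cdot\theta'=\theta'\cdot\theta=0$, so it is a positive multiple of $\theta$. Thus there is only one component, which is a torus of square zero. In its neighborhood $S^1\times(S^1\times D^2)$, the product of $S^1$ with a connected closed $k$-strand braid is a torus in the class $k\theta$.
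\end{proof}

\begin{theorem}\label{thm:main}
Let $L$ be an admissible link, and let $0\neq\beta\in H_2(X_L;\Z)$. Then $g(\beta)\geq1+\frac12\beta^2$, with equality if and only if $\beta$ is a root of $\Gamma$.
\end{theorem}

\begin{proof}
The inequality is in Theorem~\ref{thm:coherent}, and Proposition~\ref{prop:realize} gives equality for roots. Conversely, suppose that equality holds. Then $\beta^2\geq-2$. Equality also holds for every element of $W\beta$, because $W\subset G(X_L)$. All these elements are coherent by Theorem~\ref{thm:coherent}, so $\beta$ is a root by Lemma~\ref{lem:roots}.
\end{proof}

The intersection form is even, so Theorem~\ref{Thm:main} follows.

\begin{proof}[Proof of Corollary~\ref{Cor:spheres}]
Applying Dehn twists to the zero sections produces spheres in all real root classes. Conversely, an embedded sphere of square $-2$ lifts to the universal cover of $P_\Gamma$, which is the plumbing along the universal covering tree. The lift has square $-2$ and lies in the plumbing along a finite subtree. Its class is coherent by Theorem~\ref{thm:coherent}, and the projection of a coherent class is coherent. This applies to the whole $W$-orbit of the original class, which is therefore a root by Lemma~\ref{lem:roots}. It is a real root, since imaginary roots have nonnegative square.
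\end{proof}

\subsection{Diffeomorphisms}
Suppose that $\Gamma$ is connected and that the form is nondegenerate and indefinite. Then there are infinitely many real roots. Let $Z\subset\mathbb P(\Lambda\otimes\R)$ be the set of accumulation points of the lines they span. It is nonempty, closed and $W$-invariant. Each line in $Z$ is isotropic, and is spanned by a vector with nonnegative coordinates.

\begin{proof}[Proof of Theorem~\ref{Thm:diff}]
By Theorem~\ref{thm:main}, the group $G(X)$ preserves the set of roots. For connected $\Gamma$, the group of automorphisms of $\Lambda$ preserving this set is generated by $W$, $\Aut(\Gamma)$ and $-1$; see \cite[Corollary 5.10]{Kac}. We have seen that $W\subset G(X)$. For a tree plumbing, the automorphisms of $\Gamma$ are realized by permuting the disk bundles. If we choose all plumbing points to be real, complex conjugation realizes $-1$. This proves (a).

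In (b), the boundary of $X$ is a rational homology sphere. By Boyer \cite{Bo}, every isometry acting trivially on the finite group $\Lambda^*/\Lambda$ is induced by a homeomorphism. Hence homeomorphisms induce a subgroup of finite index in $O(\Lambda)$. By (a), it suffices to show that $W$ has infinite index in $O(\Lambda)$.

If it did not, $W$ would be a lattice in $O(b^+,b^-)$ by \cite{BHC}. All its orbits on the space of isotropic lines would then be dense \cite[Lemma 8.5]{Mo}. So $Z$ would contain every isotropic line, and every nonzero isotropic vector would lie in the closed positive orthant or in its negative. For $b^+,b^-\geq2$, the set of nonzero isotropic vectors is connected and invariant under $-1$. This is a contradiction.
\end{proof}

\subsection{Comparison with Seiberg--Witten theory}

\begin{proposition}\label{prop:SW}
Let $X$ be as in Theorem~\ref{Thm:diff}(b), and let $X'$ be a closed four-manifold containing $X$. Then every Seiberg--Witten basic class of $X'$ vanishes on $H_2(X;\Z)$.
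\end{proposition}

\begin{proof}
We have $b^+(X')>1$, so the set of basic classes is finite and invariant under diffeomorphisms. The Dehn twists extend to $X'$. Each basic class therefore takes only finitely many values on the real roots, and so it vanishes on the lines in $Z$.

These lines span a nonzero $W$-invariant subspace $V$. By nondegeneracy, some $v\in V$ has $v\cdot\alpha_i\neq0$ for some $i$. Then $s_iv-v$ is a nonzero multiple of $\alpha_i$, so $\alpha_i\in V$. Since $\Gamma$ is connected, applying further reflections shows that $V$ contains all the $\alpha_j$.
\end{proof}

\end{document}
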